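\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\ES}{\mathscr{S}}
\newcommand{\EU}{\mathscr{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Xss}{X^{\mathrm{ss}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ker}{Ker}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\subjclass[2020]{Primary 14G35, Secondary 11G18, 14C25}

\begin{document}

\title[E-O strata and Tate classes]{Ekedahl-Oort strata and Tate classes below the middle dimension on unitary Shimura varieties}
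\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}\setcounter{tocdepth}{2}

\begin{abstract}
Let $X$ be the reduction at an inert prime $p>2$ of a compact unitary Shimura variety of signature $(n,1)$. Its supersingular locus has dimension $\lfloor n/2\rfloor$, and the usual Lefschetz argument shows that it detects the cohomology of $X$ up to degree $n/2$. We prove that it detects the cohomology up to degree $n$, torsion included, except for classes whose Hecke polynomial at $p$ has an explicit factor. We deduce the Tate conjecture for cycles of every dimension $j\leq n/2$ on $X$, away from an explicit set of Satake parameters. The cycles are the irreducible components of the closure of the Ekedahl-Oort stratum of dimension $j$. In odd degrees we obtain the corresponding cases of the generalized Tate conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

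The Ekedahl-Oort stratification was introduced for Siegel modular varieties in \cite{Oort}. It was extended to PEL type by Moonen, Wedhorn and Viehmann (see \cite{VieW}), and to Hodge type by Zhang \cite{Zhang}, who determined the dimensions and the closures of the strata. Strata are algebraic cycles with no counterpart in characteristic zero, so it is natural to ask how much of the cohomology they account for.

A supersingular stratum has many irreducible components, and these should supply Tate classes. Tian and Xiao \cite{TX} confirmed this for Hilbert modular varieties, Helm, Tian and Xiao \cite{HTX} for certain unitary Shimura varieties, and Xiao and Zhu \cite{XZ} in much greater generality. These results assume that the Satake parameter at $p$ is generic, and they concern cycles of the \emph{middle} dimension.

Here we treat all the lower dimensions, for signature $(n,1)$ at an inert prime. The cohomology in question is endoscopic and non-tempered. In characteristic zero, Bergeron, Millson and Moeglin \cite{BMM} proved the Hodge conjecture for the ball quotients attached to Hermitian forms, outside the range of dimensions between $n/3$ and $2n/3$. The special fiber has further Tate classes, because classes of Hodge type $(a,b)$ with $a\neq b$ can become Tate.

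Let $X$ be the geometric special fiber (see 1.1), which is smooth and projective of dimension $n$. Put $N=n+1$ and $q=p^2$. Let $Z_r$ be the closure of the stratum of dimension $r$, so that $\Xss=Z_{\lfloor n/2\rfloor}$ is the supersingular locus. Let $\HH$ be the spherical Hecke algebra at $p$ and $H(T)\in\HH[T]$ the Hecke polynomial, of degree $N$. Let $Y$ be the Frobenius, normalized by an operator of finite order. Our results are the following.

1) (Theorem \ref{main}) Let $i\leq n$. On the kernel of $H^i(X,\Lambda)\to H^i(\Xss,\Lambda)$, the polynomial $H(T)$ is divisible by
$$\prod_{a=0}^{n-i}(T-q^aY)(T-q^{n-a}Y^{-1}).$$
Here $\Lambda$ may be $\ZZ/\ell^e$, $\ZZ_\ell$ or $\Ql$, for any prime $\ell\neq p$.

2) (Theorem \ref{tate}) Let $j\leq n/2$, and let $\chi$ be a character of $\HH$. Assume that there is no root of unity $\zeta$ for which $\prod_{a=j}^{n-j}(T-\zeta q^a)(T-\zeta^{-1}q^a)$ divides $\chi(H)$. Then the Tate classes in the $\chi$-part of $H^{2n-2j}(X,\Ql(n-j))$ are linear combinations of classes of components of $Z_j$. Frobenius has no non-trivial Jordan block at the corresponding eigenvalues.

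3) (Corollary \ref{oneroot}) Let $i\leq n$, and assume that $\chi(H)$ has at most one root of weight $i$. Then the whole $\chi$-part of $H^{2n-i}(X,\Ql)$ is supported on $Z_{\lceil i/2\rceil}$. This is the smallest possible dimension for a support.

4) (Corollary \ref{arthur}) If the Satake parameter is tempered apart from a single segment, then 3) applies to every $i<n$. In contrast with the middle dimension, the tempered part need not be generic.

This falls short of the Tate conjecture for $X$ in two ways. We construct no cycles of dimension greater than $n/2$. For $j>n/4$ we also prove nothing about the Tate classes excluded in 2).

The case $j=n/2$ of 2) is a form of the theorem of Xiao and Zhu, and the case $i=n$ of 1) refines the congruence relation of B\"ultel, Wedhorn \cite{BW} and Koskivirta \cite{Kos}. The range $i\leq n/2$ follows from the affineness of the strata \cite{Box}, \cite{GK}. So the new range is $n/2<i<n$.

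For the proof, we restrict a class of degree $i$ to $Z_i$, which loses no information. We then show that on $Z_i\smallsetminus\Xss$ the Hecke correspondences at $p$ satisfy a stronger congruence relation than they do on $X$. That such strata carry parabolically induced representations is an idea of Boyer, developed in \cite{HT} and \cite{MV}. Koshikawa \cite{Kosh} used Hecke operators at $p$ in a related way to prove vanishing theorems. We need only an elementary form of this idea, which we prove directly. The step from $\Xss$ to $Z_j$ uses Lusztig's computations \cite{Lus}, as in the work of Li and Zhang \cite[\S5.3]{LZ}. No trace formula is used.

\section{Strata and Hecke polynomials}

\subsection{The Shimura variety}

Let $p>2$ be a prime, $q=p^2$, $k=\overline{\FF}_p$ and $W=W(k)$. Put $\ZZ_q=W(\FF_q)$ and $\QQ_q=\ZZ_q[1/p]$.

We fix a simple PEL datum of type A as in \cite[\S5]{Kot}. Let $G$ be its group, $F$ the center of its algebra, and $F^+$ the maximal totally real subfield of $F$. We make three assumptions.

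a) The signature is $(n,1)$ at one real place of $F^+$ and $(N,0)$ at the others, where $N=n+1\geq2$.

b) The group $G^{\mathrm{ad}}$ is anisotropic. This is automatic if $F^+\neq\QQ$.

c) The datum is unramified at $p$, the prime $p$ splits completely in $F^+$, and every prime of $F^+$ above $p$ is inert in $F$.

Fix an embedding $\overline{\QQ}\to\overline{\QQ}_p$. The real place of signature $(n,1)$ then determines a prime $\mathfrak p\mid p$ of $F^+$. Take a level which is hyperspecial at $p$ and sufficiently small away from $p$. Kottwitz's moduli scheme of tuples $(A,\iota,\lambda,\bar\eta)$ is smooth of relative dimension $n$ over $\ZZ_q$. It is projective by b), see \cite{MP}. We write $\ES$ for its base change to $W$, and $X=\ES\otimes k$.

For $\mathfrak q\mid p$, Morita equivalence turns $A[\mathfrak q^\infty]$ into a principally polarized $p$-divisible group of height $2N$ with an action of $\ZZ_q$. Its signature is $(N,0)$ if $\mathfrak q\neq\mathfrak p$ and $(n,1)$ if $\mathfrak q=\mathfrak p$, for a suitable order of the two embeddings of $\ZZ_q$. For a point $x$, we denote the group at $\mathfrak p$ by $\GG_x$.

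Let $\mathrm{Fr}:X\to X$ be the $q$-Frobenius endomorphism over $k$. Let $\langle p\rangle$ be the automorphism which multiplies the level structure by $p$. It has finite order and commutes with $\mathrm{Fr}$. We put
$$\Phi=\mathrm{Fr}\circ\langle p\rangle^{-1}.$$
Thus $\Phi(x)$ is obtained by transporting all the structures on $A_x$ along the quasi-isogeny $A_x\to A_x^{(q)}$ which is $p^{-1}$ times the relative Frobenius.

We fix a prime $\ell\neq p$. The letter $\Lambda$ stands for $\ZZ/\ell^e$, $\overline{\FF}_\ell$, $\ZZ_\ell$ or $\Ql$.

\subsection{Ekedahl-Oort strata}

We gather the known results that we need.

\begin{theorem}\label{known}
The Ekedahl-Oort stratification of $X$ has $n+1$ strata $X_0,\dots,X_n$, with the following properties.

1) The stratum $X_r$ is smooth of pure dimension $r$, with closure $Z_r=\bigcup_{s\leq r}X_s$.

2) Every $X_r$ is affine.

3) The supersingular locus is $\Xss=Z_{\lfloor n/2\rfloor}$. If $1\leq h\leq N/2$ and $x\in X_{N-h}(k)$, then the slopes of $\GG_x$ are $\frac12-\frac1{2h}$, $\frac12$, $\frac12+\frac1{2h}$, with multiplicities $2h$, $2N-4h$, $2h$.

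4) If $r\leq n/2$, then the Frobenius weights of $H^{r+a}_c(X_r,\Ql)$ are at most $2a+1$.
\end{theorem}

\begin{proof}
For 1), see \cite{VieW} or \cite[Proposition 3.1.5]{Zhang}. The index set ${}^JW$ has one element of each length $0,\dots,n$, and it is totally ordered by the Bruhat order. For 2), see \cite{Box} or \cite{GK}. Part 3) follows from the classification of unitary Dieudonn\'e modules in \cite[\S\S3--5]{BW}.

By Rapoport-Zink uniformization and \cite{VolW}, the connected components of $X_r$ for $r\leq n/2$ are Coxeter varieties of the finite unitary group in $2r+1$ variables. By \cite{Lus} (see also \cite[\S5.3]{LZ}), the eigenvalues of the $q$-Frobenius on $H_c^{r+a}$ of such a variety belong to $\{p^{2a},-p^{2a+1}\}$. This gives 4).
\end{proof}

Put $U=X\smallsetminus\Xss$ and
$$K^i(\Lambda)=\Ker\big(H^i(X,\Lambda)\to H^i(\Xss,\Lambda)\big).$$
This is also the image of $H^i_c(U,\Lambda)$ in $H^i(X,\Lambda)$.

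\begin{lemma}\label{lef}
Let $0\leq i\leq n$.

1) The restriction $H^i(X,\Lambda)\to H^i(Z_i,\Lambda)$ is injective.

2) The kernel of $H^i(X,\Ql)\to H^i(Z_{\lceil i/2\rceil},\Ql)$ is contained in $K^i(\Ql)$.
\end{lemma}

\begin{proof}
For $r>i$ we have $H^i_c(X_r,\Lambda)=0$, since $X_r$ is smooth and affine. Hence $H^i_c(X\smallsetminus Z_i,\Lambda)=0$, which proves 1).

For 2) we may assume that $\lceil i/2\rceil\leq n/2$. If $\lceil i/2\rceil<r\leq n/2$, then the weights of $H^i_c(X_r,\Ql)$ are at most $2(i-r)+1\leq i-1$. So the kernel of $H^i(\Xss,\Ql)\to H^i(Z_{\lceil i/2\rceil},\Ql)$ has weights less than $i$. It therefore has zero intersection with the image of $H^i(X,\Ql)$, which is pure of weight $i$.
\end{proof}

\subsection{The Hecke polynomial}

Let $V$ be a Hermitian space of dimension $N$ over $\QQ_q$ which contains a self-dual lattice. The group $\mathrm U(V)$ acts transitively on the self-dual lattices. Let $\HH=\HH_N$ be the spherical Hecke algebra over $\ZZ[1/p]$. Its elements are the $\mathrm U(V)$-invariant functions $t(L,L')$ on pairs of self-dual lattices which have finite support in $L'$ for fixed $L$. The Cartan decomposition gives $t(L,L')=t(L',L)$.

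Put $m=\lfloor N/2\rfloor$. Choose a self-dual lattice $L$ and a flag $V_1\subset\dots\subset V_m$ of isotropic subspaces with $\dim V_s=s$. For a self-dual lattice $L'$, define integers $a_s(L')$ by the generalized indices
$$[L'\cap V_s:L\cap V_s]=q^{a_1(L')+\dots+a_s(L')}.$$
The unnormalized Satake transform is
$$S(t)=\sum_{L'}t(L,L')\,y_1^{a_1(L')}\cdots y_m^{a_m(L')}\in\ZZ[1/p][y_1^{\pm1},\dots,y_m^{\pm1}].$$
It does not depend on the choices. By the Satake isomorphism \cite{Car}, it identifies $\HH$ with the ring of Laurent polynomials which are invariant under permutations and inversions of the elements $x_s=p^{-n}q^{s-1}y_s$. For instance, when $N=2$ the basic Hecke operator has transform $y_1+(p-1)+qy_1^{-1}$.

\begin{definition}\label{heckepol}
The \emph{Hecke polynomial} is the monic polynomial $H\in\HH[T]$ of degree $N$ with
$$S(H)=(T-p^n)^{N-2m}\prod_{s=1}^m(T-q^{s-1}y_s)(T-q^{N-s}y_s^{-1}).$$
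For $h\geq1$ and a variable $Y$, we put
$$P_h(T,Y)=\prod_{a=0}^{h-1}(T-q^aY)(T-q^{n-a}Y^{-1}).$$
For $1\leq h\leq m$, we let $I_h\subset\HH[Y^{\pm1}]$ be the ideal of those $\theta$ for which $S(\theta)$ vanishes after the substitution $y_1=\dots=y_h=Y$.
\end{definition}

We have $I_1\subset\dots\subset I_m$. The substitution turns $S(H)$ into a multiple of $P_h$, which is monic in $T$. Hence \emph{the remainder of $H$ on division by $P_h$ has coefficients in $I_h$.}

For a self-dual lattice $L'$, put
$$a(L')=a_1(L')+\dots+a_h(L'),\qquad L'_0=(L'\cap V_h^\perp)/(L'\cap V_h).$$
Then $L'_0$ is a self-dual lattice in $V_h^\perp/V_h$.

\begin{lemma}\label{satake}
Let $\theta=\sum_bt_bY^b$ belong to $I_h$. Then
$$\sum_b\sum_{L'}t_b(L,L')\,Y^{b+a(L')}[L'_0]=0$$
in the free $\ZZ[1/p][Y^{\pm1}]$-module on the self-dual lattices of $V_h^\perp/V_h$.
\end{lemma}

\begin{proof}
The lattice $L$ is the orthogonal sum of a copy of $L_0$ and a hyperbolic lattice of rank $2h$ containing $L\cap V_h$. So the stabilizer of $(L,V_h)$ surjects onto the unitary group of $L_0$, and the sum is invariant under the latter group. It is therefore of the form $\sum\theta'(L_0,L_0')[L_0']$ with $\theta'\in\HH_{N-2h}[Y^{\pm1}]$.

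Compute $S(\theta')$ with the flag $(V_s/V_h)_{s>h}$. The result is $S(\theta)$ with $y_1=\dots=y_h=Y$, which is zero. Since $S$ is injective, $\theta'=0$.
\end{proof}

\section{Hecke correspondences outside the supersingular locus}

By a \emph{$\mathfrak p$-isogeny} between two points of $\ES$ we mean a quasi-isogeny which respects the endomorphisms, the polarizations and the level structures, and which is an isomorphism on the $\mathfrak q$-divisible groups for the primes $\mathfrak q\neq\mathfrak p$ above $p$.

In 2.1 and 2.2 we fix $1\leq h\leq N/2$ and a point $x\in X_{N-h}(k)$.

\subsection{Isogenies at a point}

Let $M=M_0\oplus M_1$ be the contravariant Dieudonn\'e module of $\GG_x$, graded by the action of $\ZZ_q$. Let $\mathsf F$ be its Frobenius. We number the two pieces so that $\dim M_0/\mathsf FM_1=n$ and $\dim M_1/\mathsf FM_0=1$. Put $\varphi=p^{-1}\mathsf F^2$.

A $\mathfrak p$-isogeny from $x$ to $x'\in X(k)$ gives a self-dual lattice $M'\subset M[1/p]$, and $M'$ determines $x'$. We call such lattices \emph{admissible}. In signature $(N,0)$ the operator $p^{-1}\mathsf F^2$ is bijective. So $\varphi M'$ is again admissible, and its point is $\Phi(x')$.

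\begin{lemma}\label{point}
1) We have $M=M^+\oplus M^0\oplus M^-$, where the summands have slopes $>\frac12$, $=\frac12$ and $<\frac12$. In the resulting decomposition $\GG_x=\GG^+\times\GG^0\times\GG^-$, the groups $\GG^+$ and $\GG^+\times\GG^0$ have signatures $(h,1)$ and $(N-h,1)$.

2) Every admissible lattice is of the form
$$M'=\varphi^aM^+\oplus M'^0\oplus\varphi^aM^-,\qquad \varphi M'^0=M'^0.$$
Here $q^a$ is the degree of the induced quasi-isogeny on $\GG^+$.

3) For each $e$, only finitely many admissible lattices lie between $p^eM$ and $p^{-e}M$.
\end{lemma}

\begin{proof}
Both $M_0$ and $\varphi M_0$ have colength one in $p^{-1}\mathsf FM_1$. Both $M_1$ and $\varphi M_1$ contain $\mathsf FM_0$ with colength one. As $x$ is not supersingular, $\mathsf F^2$ has Hodge slopes $(0,1,\dots,1,2)$ on each $M_s$. Its Newton slopes are $1-\frac1h$, $1$, $1+\frac1h$, with multiplicities $h$, $N-2h$, $h$.

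So the break points of the Newton polygon lie on the Hodge polygon. By \cite[Theorem 1.6.1]{Katz}, each $M_s$ is the sum of its isoclinic parts, $\varphi M^0_s=M^0_s$, and $\varphi M_s^+\subset M_s^+$ has colength one.

The group $\GG^+$ has dimension $h+1$. The two components of its Lie algebra have dimensions at most $h$ and at most $1$, so its signature is $(h,1)$. The same reasoning applies to $\GG^+\times\GG^0$. This proves 1).

All of this holds for $M'$ as well. Let $a$ be the largest integer with $M_0'^+\subset\varphi^aM_0^+$. The operator $\varphi$ is topologically nilpotent on $\varphi^aM_0^+$, with cokernel of length one. Hence any element outside $\varphi^{a+1}M_0^+$ generates $\varphi^aM_0^+$ under $W$ and $\varphi$. It follows that $M_0'^+=\varphi^aM_0^+$.

The signature gives $\mathsf FM_1^+=pM_0^+$, and likewise for $M'$. Thus $M'^+=\varphi^aM^+$, which has relative colength $2a$ in $M^+$. Both $M'$ and $\varphi^aM$ are self-dual, so $M'^-=\varphi^aM^-$. This proves 2).

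Finally, a lattice on which $\varphi$ is bijective is generated by its fixed vectors, and these form a $\ZZ_q$-lattice. So 3) follows from 2).
\end{proof}

\subsection{Isogenies over a complete local ring}

Let $\mathcal O$ be the ring of integers of a finite extension of $W[1/p]$, and let $\tilde x\in\ES(\mathcal O)$ lift $x$. Let $L$ be the Tate module of $\GG_{\tilde x}$. After scaling the form given by the polarization by a unit, it is a self-dual lattice in a Hermitian space $V$ as in 1.3.

Each self-dual lattice $L'\subset V$ defines a $\mathfrak p$-isogeny $\tilde x\to\tilde x_{L'}$ over the ring of integers of a finite extension. Let $x_{L'}\in X(k)$ be the reduction of $\tilde x_{L'}$.

The next lemma is a simple case of the Hodge-Newton filtration of \cite{MV}.

\begin{lemma}\label{filtration}
The subgroups $\GG^+\subset\GG^+\times\GG^0$ of $\GG_x$ lift to $\ZZ_q$-stable $p$-divisible subgroups $\tilde\GG^+\subset\tilde\GG^{\geq0}$ of $\GG_{\tilde x}$. Their rational Tate modules are an isotropic subspace $V_h\subset V$ of dimension $h$ and its orthogonal $V_h^\perp$. These subspaces are preserved by $\mathfrak p$-isogenies.
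\end{lemma}

\begin{proof}
Let $R'\to R$ be a surjection of Artinian quotients of $\mathcal O$ with square-zero kernel. Suppose that one of the two subgroups has been lifted to $\mathbb H\subset\GG_{\tilde x,R}$. Evaluate the covariant crystals on $R'$, and consider
$$\mathbb D(\mathbb H)_{R'}\longrightarrow\mathbb D(\GG_{\tilde x,R})_{R'}\longrightarrow\Lie\GG_{\tilde x,R'}.$$
By Lemma \ref{point} 1), modulo the maximal ideal this map is injective on one graded piece and surjective on the other. So its kernel is a graded direct summand which lifts the Hodge filtration of $\mathbb H$. By Grothendieck-Messing theory, $\mathbb H$ lifts to $R'$ together with its $\ZZ_q$-action and its map to $\GG_{\tilde x}$. The lifted map is a closed immersion by Nakayama's lemma. Passing to the limit gives the two subgroups.

A homomorphism of $p$-divisible groups over $\mathcal O$ vanishes if the special fibers have no common slope. Apply this to the map $\tilde\GG^+\to(\tilde\GG^{\geq0})^\vee$ given by the polarization. It shows that the two Tate modules are orthogonal, and their dimensions over $\QQ_q$ add up to $N$. The same remark proves the last statement.
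\end{proof}

\begin{proposition}\label{zerocycle}
1) For $b\geq0$, the point $\Phi^b(x_{L'})$ depends only on $b+a(L')$ and $L'_0$.

2) If $\theta=\sum_{b\geq0}t_bY^b$ belongs to $I_h$, then the zero-cycle
$$\sum_b\sum_{L'}t_b(L,L')\,[\Phi^b(x_{L'})]$$
on $X$ is zero.
\end{proposition}

\begin{proof}
Apply Lemma \ref{filtration} to $\tilde x$ and to $\tilde x_{L'}$. The Tate module of a $p$-divisible subgroup is saturated. So the first two graded pieces of $\GG_{\tilde x_{L'}}$ have Tate modules $L'\cap V_h$ and $L'_0$.

The quasi-isogeny on the first piece therefore has degree $q^{a(L')}$. By Tate's theorem, the second piece and its quasi-isogeny from $\tilde\GG^{\geq0}/\tilde\GG^+$ are determined by $L_0'$. By Lemma \ref{point} 2), the admissible lattice of $\Phi^b(x_{L'})$ is
$$\varphi^{b+a(L')}M^+\oplus M'^0\oplus\varphi^{b+a(L')}M^-,$$
where $M'^0$ depends only on $L'_0$. This proves 1). Part 2) follows from 1) and Lemma \ref{satake}.
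\end{proof}

\subsection{The action on the cohomology of the integral model}

Let $\eta$ be the generic point of $\operatorname{Spec}W$. An element $t\in\HH$ defines the finite \'etale correspondence $\tilde x\mapsto\sum t(L,L')[\tilde x_{L'}]$ on $\ES_\eta$. It acts on
$$H^i(\ES_{\bar\eta},\Lambda)=H^i(\ES,\Lambda)=H^i(X,\Lambda)$$
by pull back along the second projection, followed by the weighted trace along the first. This action of $\HH$ commutes with Frobenius and with $\langle p\rangle$. We let $Y$ act as $\Phi^*$, so that $H^i(X,\Lambda)$ is a module over $\HH[Y^{\pm1}]$.

Put $\EU=\ES\smallsetminus\Xss$. We write $u$ for the inclusion of $\EU$ in $\ES$, and for its base changes.

\begin{construction}\label{trace}
Let $\Lambda=\ZZ/\ell^e$ and $t\in\HH$. Let $C_t\subset\ES\times_W\ES$ be the closure of the support of the correspondence, with projections $\pi_1$ and $\pi_2$.

Every $k$-point of $C_t$ lifts to characteristic zero. It is therefore a pair of points related by a $\mathfrak p$-isogeny which is bounded in terms of $t$. Hence $\pi_1^{-1}(\EU)=\pi_2^{-1}(\EU)$. By Lemma \ref{point} 3), the proper map $\pi_1$ is finite over $\EU$.

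On $\ES_\eta$ the weighted trace is a map of sheaves $\pi_{1*}\Lambda\to\Lambda$. Let $g:\ES_\eta\to\EU$ be the inclusion. Since $\EU$ is normal, $g_*\Lambda=\Lambda$. By adjunction the trace extends to a map $w_t:\pi_{1*}\Lambda\to\Lambda$ on $\EU$.

A map of sheaves commutes with specialization. So for $x\in U(k)$ and any lift $\tilde x$, the stalk of $w_t$ at $x$ sends a function $f$ on $\pi_1^{-1}(x)$ to
$$\sum_{L'}t(L,L')f(x,x_{L'}).$$

We obtain an operator
$$H^i(\ES,u_!\Lambda)\xrightarrow{\pi_2^*}H^i(C_t,u_!\Lambda)=H^i(\ES,u_!\pi_{1*}\Lambda)\xrightarrow{w_t}H^i(\ES,u_!\Lambda).$$
Restriction to $\ES_{\bar\eta}$ intertwines it with the Hecke operator $t$. By proper base change, $H^i(\ES,u_!\Lambda)=H^i_c(U,\Lambda)$, and the operator is given by the same formula on special fibers. In particular, $K^i(\Lambda)$ is a submodule of $H^i(X,\Lambda)$ over $\HH[Y^{\pm1}]$.
\end{construction}

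\begin{proposition}\label{kill}
Let $1\leq h\leq N/2$, $\theta\in I_h$ and $\alpha\in K^i(\Lambda)$. Then $\theta\alpha$ restricts to zero on $Z_{N-h}$.
\end{proposition}

\begin{proof}
By passing to limits and extending scalars, it is enough to treat $\Lambda=\ZZ/\ell^e$. The operator $\Phi^*$ is invertible on the cohomology of $Z_{N-h}$. So we may assume that $\theta=\sum_{b\geq0}t_bY^b$.

Let $C\subset X\times X$ be the union of the sets $(1\times\Phi^b)(C_{t_b}\otimes k)$. Again $\pi_1^{-1}(U)=\pi_2^{-1}(U)$, and this set is finite over $U$. Define a map of sheaves on $U$ by
$$w=\sum_bw_{t_b}\circ(1\times\Phi^b)^*:\ \pi_{1*}\Lambda_C\longrightarrow\Lambda.$$
Choose $\tilde\alpha\in H^i_c(U,\Lambda)$ with image $\alpha$. By Construction \ref{trace}, $\theta\alpha$ is the image of $w(\pi_2^*\tilde\alpha)\in H^i_c(U,\Lambda)$.

Let $x$ be a $k$-point of $Z_{N-h}\cap U$. It lies in $X_{N-h'}$ for some $h'$ with $h\leq h'\leq N/2$, and $\theta\in I_{h'}$. The stalk of $w$ at $x$ is evaluation on the zero-cycle of Proposition \ref{zerocycle} 2), so it vanishes. Thus $w$ restricts to the zero map of sheaves on $Z_{N-h}\cap U$.

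It follows that $w(\pi_2^*\tilde\alpha)$ restricts to zero in $H^i_c(Z_{N-h}\cap U,\Lambda)$. Its image in $H^i(Z_{N-h},\Lambda)$ is the restriction of $\theta\alpha$.
\end{proof}

\section{Cohomology carried by the supersingular strata}

\subsection{A Lefschetz theorem for the supersingular locus}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $0\leq i\leq n$. If $i\leq n/2$, then $K^i(\Lambda)=0$. In general, the coefficients of the remainder of $H(T)$ on division by $P_{N-i}(T,Y)$ annihilate $K^i(\Lambda)$.
\end{theorem}

\begin{proof}
If $i\leq n/2$, then $Z_i\subset\Xss$, and we apply Lemma \ref{lef} 1). Otherwise $h=N-i$ satisfies $1\leq h\leq N/2$. Let $\theta$ be a coefficient of the remainder. Then $\theta\in I_h$, as noted after Definition \ref{heckepol}. For $\alpha\in K^i(\Lambda)$, the class $\theta\alpha$ vanishes on $Z_i$ by Proposition \ref{kill}. It is then zero by Lemma \ref{lef} 1).
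\end{proof}

Let $\Lambda$ be $\Ql$ or $\overline{\FF}_\ell$. For a homomorphism $\chi:\HH\to\Lambda$, put $H_\chi=\chi(H)\in\Lambda[T]$. A subscript $\chi$ on a module denotes the generalized eigenspace of $\HH$. A subscript $\chi,\lambda$ denotes the joint generalized eigenspace on which $Y$ has the eigenvalue $\lambda\in\Lambda^\times$.

\begin{corollary}\label{inject}
Let $i\leq n$, and assume that $P_{N-i}(T,\lambda)$ does not divide $H_\chi$. Then $H^i(X,\Lambda)_{\chi,\lambda}\to H^i(\Xss,\Lambda)$ is injective. This applies in particular if $\lambda^2=q^i$ and one of $\lambda,q\lambda,\dots,q^{n-i}\lambda$ is not a multiple root of $H_\chi$.
\end{corollary}

\begin{proof}
Some coefficient of the remainder is non-zero at $(\chi,\lambda)$. It acts invertibly on $K^i(\Lambda)_{\chi,\lambda}$, so this space is zero. If $\lambda^2=q^i$, then $P_{N-i}(T,\lambda)=\prod_{a=0}^{n-i}(T-q^a\lambda)^2$.
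\end{proof}

\subsection{Tate classes and supports}

From now on $\Lambda=\Ql$, and we omit it from the notation. A class is \emph{supported} on a closed subset $Z\subset X$ if it comes from the cohomology of $X$ with supports in $Z$.

\begin{proposition}\label{support}
Let $i\leq n$, and assume that $P_{N-i}(T,\lambda)$ does not divide $H_\chi$. Then $H^{2n-i}(X)_{\chi,q^n/\lambda}$ is supported on $Z_{\lceil i/2\rceil}$.
\end{proposition}

\begin{proof}
For the Poincar\'e pairing, the elements of $\HH$ are self-adjoint because $t(L,L')=t(L',L)$. The adjoint of $Y$ is $q^nY^{-1}$. So $H^{2n-i}(X)_{\chi,q^n/\lambda}$ is orthogonal to every joint generalized eigenspace of $H^i(X)$ other than $H^i(X)_{\chi,\lambda}$.

The submodule $K^i$ is the sum of its generalized eigenspaces, and $K^i_{\chi,\lambda}=0$ by Corollary \ref{inject}. Hence our space is orthogonal to $K^i$. By Lemma \ref{lef} 2), it is orthogonal to the kernel of $H^i(X)\to H^i(Z_{\lceil i/2\rceil})$. By Poincar\'e duality, the orthogonal of this kernel is the image of $H^{2n-i}_{Z_{\lceil i/2\rceil}}(X)$.
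\end{proof}

Recall that a \emph{Tate class} in $H^{2n-2j}(X)(n-j)$ is a class fixed by some power of Frobenius.

\begin{definition}
Let $0\leq j\leq n/2$. We say that $\chi$ is \emph{$j$-exceptional} if there is a root of unity $\zeta$ such that
$$\prod_{a=j}^{n-j}(T-\zeta q^a)(T-\zeta^{-1}q^a)\quad\text{divides}\quad H_\chi(T).$$
\end{definition}

\begin{theorem}\label{tate}
Let $0\leq j\leq n/2$, and assume that $\chi$ is not $j$-exceptional.

1) Every Tate class in $H^{2n-2j}(X)(n-j)_\chi$ is a $\Ql$-linear combination of the classes of the irreducible components of $Z_j$.

2) On the part of $H^{2n-2j}(X)(n-j)_\chi$ where its eigenvalues are roots of unity, Frobenius acts semisimply.
\end{theorem}

\begin{proof}
The operators $Y$ and $\mathrm{Fr}^*$ differ by a commuting operator of finite order. So the part described in 2) is the sum of the spaces $H^{2n-2j}(X)_{\chi,q^n/\lambda}$, where $\lambda=\zeta q^j$ and $\zeta$ runs over the roots of unity. We have
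$$P_{N-2j}(T,\zeta q^j)=\prod_{a=j}^{n-j}(T-\zeta q^a)(T-\zeta^{-1}q^a).$$
By Proposition \ref{support}, each of these spaces is supported on $Z_j$. As $Z_j$ has pure dimension $j$, the space $H^{2n-2j}_{Z_j}(X)(n-j)$ is spanned by the classes of its components. These classes are all fixed by some power of Frobenius. Both statements follow.
\end{proof}

A number is said to have \emph{weight} $i$ if it is algebraic and all its complex absolute values are $q^{i/2}$.

\begin{corollary}\label{oneroot}
Let $i\leq n$. Assume that $H_\chi$ has at most one root of weight $i$, counted with multiplicity. Then $H^i(X)_\chi$ injects into $H^i(\Xss)$, and $H^{2n-i}(X)_\chi$ is supported on $Z_{\lceil i/2\rceil}$. If $i$ is even, every class in $H^{2n-i}(X)_\chi$ is algebraic.
\end{corollary}

\begin{proof}
An eigenvalue $\lambda$ of $Y$ on $H^i(X)$ has weight $i$. The polynomial $P_{N-i}(T,\lambda)$ is divisible by $(T-\lambda)(T-q^i/\lambda)$, and both of these roots have weight $i$. So it does not divide $H_\chi$. Now apply Corollary \ref{inject} and Proposition \ref{support}.
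\end{proof}

\begin{remark}
A non-zero class of degree $2n-i$ cannot be supported on a subset of dimension less than $i/2$. So in Corollary \ref{oneroot} the coniveau is as large as the degree allows. For odd $i$, this proves the generalized Tate conjecture for $H^{2n-i}(X)_\chi$.
\end{remark}

\section{Satake parameters of Arthur type}

\subsection{Segments}

We translate the hypotheses of Section 3 into conditions on Satake parameters. Fix an isomorphism $\Ql\cong\mathbb C$. The \emph{Satake parameter} of $\chi$ is the multiset of roots of $H_\chi(p^nT)$. For $z\in\mathbb C$ with $|z|=1$, the \emph{segment} of center $z$ and length $d$ is
$$\{zq^{(d-1)/2},\,zq^{(d-3)/2},\,\dots,\,zq^{(1-d)/2}\}.$$

We say that $\chi$ is \emph{of Arthur type} if its Satake parameter is a sum of segments. This is the shape of the unramified components of a discrete automorphic representation whose Arthur parameter has tempered cuspidal constituents. The lengths record the Arthur $\mathrm{SL}_2$. We use this shape only as a hypothesis.

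\begin{corollary}\label{arthur}
Let $\chi$ be of Arthur type.

1) Let $j\leq n/2$. The conclusions of Theorem \ref{tate} hold unless there are two segments with centers $\zeta$ and $\zeta^{-1}$, for a root of unity $\zeta$, whose lengths are at least $N-2j$ and congruent to $N$ modulo $2$.

2) Assume that at most one segment has length greater than $1$. Then for every $i<n$, the space $H^{2n-i}(X)_\chi$ is supported on $Z_{\lceil i/2\rceil}$. In particular, the $\chi$-part of the cohomology of even degree greater than $n$ lies in the span of the components of closed supersingular Ekedahl-Oort strata.
\end{corollary}

\begin{proof}
Let $i\leq n$. A segment of length $d$ gives exactly one root of $H_\chi$ of absolute value $q^{i/2}$ if $d\geq N-i$ and $d\equiv N-i\pmod 2$. Otherwise it gives none. This root is $zq^{i/2}$, where $z$ is the center.

If $\chi$ is $j$-exceptional, then the roots $\zeta q^j$ and $\zeta^{-1}q^j$ must come from two segments as in 1). In the situation of 2), we have $N-i\geq2$, so there is at most one root of absolute value $q^{i/2}$. Hence Corollary \ref{oneroot} applies.
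\end{proof}

\subsection{Small dimensions}

We spell out the first cases with $n/4<j<n/2$.

1. Let $n=3$ and $j=1$. The supersingular locus is a union of Hermitian curves. Their classes span a space containing all Tate classes in $H^4(X)(2)_\chi$, unless
$$H_\chi=(T-\zeta q)(T-\zeta q^2)(T-\zeta^{-1}q)(T-\zeta^{-1}q^2)$$
for a root of unity $\zeta$.

2. Let $n=5$ and $j=2$. The supersingular surfaces span a space containing all Tate classes in $H^6(X)(3)_\chi$, unless the sextic $H_\chi$ is divisible by
$$(T-\zeta q^2)(T-\zeta q^3)(T-\zeta^{-1}q^2)(T-\zeta^{-1}q^3)$$
for a root of unity $\zeta$.

We do not know whether the Tate classes of an exceptional $\chi$ are algebraic in general.

\begin{thebibliography}{99}

\bibitem{BMM} N. Bergeron, J. Millson, C. Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

\bibitem{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015.

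\bibitem{BW} O. B\"ultel, T. Wedhorn, \emph{Congruence relations for Shimura varieties associated to some unitary groups}, J. Inst. Math. Jussieu 5 (2006).

\bibitem{Car} P. Cartier, \emph{Representations of $p$-adic groups: a survey}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem{GK} W. Goldring, J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).

\bibitem{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem{HTX} D. Helm, Y. Tian, L. Xiao, \emph{Tate cycles on some unitary Shimura varieties mod $p$}, Algebra Number Theory 11 (2017).

\bibitem{Katz} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem{Kosh} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, preprint, 2021.

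\bibitem{Kos} J.-S. Koskivirta, \emph{Congruence relations for Shimura varieties associated with $GU(n-1,1)$}, Canad. J. Math. 66 (2014).

\bibitem{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem{LZ} C. Li, W. Zhang, \emph{Kudla-Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).

\bibitem{Lus} G. Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976).

\bibitem{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{MV} E. Mantovan, E. Viehmann, \emph{On the Hodge-Newton filtration for $p$-divisible $\mathcal O$-modules}, Math. Z. 266 (2010).

\bibitem{Oort} F. Oort, \emph{A stratification of a moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. 195, 2001.

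\bibitem{TX} Y. Tian, L. Xiao, \emph{Tate cycles on some quaternionic Shimura varieties mod $p$}, Duke Math. J. 168 (2019).

\bibitem{VieW} E. Viehmann, T. Wedhorn, \emph{Ekedahl-Oort and Newton strata for Shimura varieties of PEL type}, Math. Ann. 356 (2013).

\bibitem{VolW} I. Vollaard, T. Wedhorn, \emph{The supersingular locus of the Shimura variety of $GU(1,n-1)$, II}, Invent. Math. 184 (2011).

\bibitem{XZ} L. Xiao, X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, preprint, arXiv:1707.05700.

\bibitem{Zhang} C. Zhang, \emph{Ekedahl-Oort strata for good reductions of Shimura varieties of Hodge type}, Canad. J. Math. 70 (2018).

\end{thebibliography}

\end{document}
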